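\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\SD}{SD}
\DeclareMathOperator{\Tr}{Tr}

\title{Quot schemes and strange duality over del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Over every del Pezzo surface, we prove Le Potier's strange duality for orthogonal classes of positive rank and positive total slope that are represented by stable sheaves: if the strange morphism is nonzero, it is an isomorphism. Stability is anticanonical and is twisted by the partner class. No lower bound on ranks or discriminants is imposed, and the first Chern classes need not be large. We then show that the conjecture fails over all other rational surfaces, except possibly for one family of elliptic surfaces. The main step is a trace formula on a Quot scheme which is not required to be finite.
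\end{abstract}
\maketitle

\section{Introduction}

Le Potier's \emph{strange duality conjecture} \cite{LP} predicts that the theta divisor on a product of two moduli spaces of sheaves puts two spaces of sections in perfect duality. Much of the evidence over rational surfaces concerns pairs in which one class has rank zero \cite{Dan,Abe,GY,Yua}. In positive ranks, the main tool has been the method of \emph{finite Quot schemes}, introduced for curves by Marian and Oprea \cite{MO} and brought to del Pezzo surfaces by Bertram, Goller, and Johnson \cite{BGJ}; see also \cite{Joh}.

The closest predecessor of this paper is the work of Goller and Lin \cite{GL}. They prove that the strange morphism is injective over $\mathbb P^2$ and certain blowups of Hirzebruch surfaces, when one moduli space is a Hilbert scheme of points and the other class has sufficiently positive first Chern class. One would like to know whether the map is also surjective, whether both ranks can be arbitrary, and whether positivity is needed. We address these three questions.

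\medskip

Let $S$ be a smooth projective rational surface over $\mathbb C$ with canonical class $K$. Classes in $\mathrm K(S)$ are written $(r,c_1,\chi)$. Let $\sigma,\rho$ have positive rank and satisfy $\chi(\sigma\cdot\rho)=0$. When $H^2(W\otimes F)=0$ on $M(\sigma)\times M(\rho)$, the determinant of $R\Gamma(W\otimes F)$ is a section $\theta$ of $\Theta_\rho\boxtimes\Theta_\sigma$, nonzero exactly where this cohomology vanishes. It defines the \emph{strange morphism}
\[\SD_{\sigma,\rho}\colon H^0(M(\rho),\Theta_\sigma)^*\to H^0(M(\sigma),\Theta_\rho),\]
whose transpose is $\SD_{\rho,\sigma}$. The conjecture, as stated in \cite[\S7]{GL}, is that this map is an isomorphism whenever it is nonzero.

On a del Pezzo surface, put $\deg=-K\cdot c_1$ and $\mu=\deg/r$. We call a torsion-free sheaf $F$ of class $\rho$ \emph{semistable} if it is $\mu$-semistable and $\chi(\sigma\cdot G)\leqslant0$ for every subsheaf $G$ of the same slope and smaller rank. It is \emph{stable} if these inequalities are strict. For the class $\sigma$ we exchange the roles of $\sigma$ and $\rho$. This is the twisted Gieseker stability of \cite{MW}, and it ensures that $\Theta_\sigma$ and $\Theta_\rho$ descend to the moduli spaces. It is ordinary Gieseker stability for $-K$ if the partner class has $c_1\in\mathbb QK$, or if the rank and degree of $F$ are coprime.

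\begin{thm}\label{main}
Let $S$ be a del Pezzo surface. Let $\sigma,\rho$ be orthogonal classes of positive rank with $\mu(\sigma)+\mu(\rho)>0$, such that $M(\sigma)$ and $M(\rho)$ contain stable sheaves. If $\SD_{\sigma,\rho}$ is nonzero, then it is an isomorphism.
\end{thm}

For the classes studied in \cite{GL}, the slope condition disappears and the twist plays no role. Write $M_H$ for the Gieseker moduli space of a polarization $H$.

\begin{cor}\label{hilb}
Let $S$ be a del Pezzo surface, $H$ any polarization, $\rho=(1,0,1-\ell)$ and $\sigma=(r,L,r\ell)$, with $r,\ell\geqslant1$ and $L$ arbitrary. Suppose $H^*(W\otimes I_Z)=0$ for some $H$-stable $W$ of class $\sigma$ and some $Z\in S^{[\ell]}$. Then
\[\SD_{\sigma,\rho}\colon H^0(S^{[\ell]},\Theta_\sigma)^*\to H^0(M_H(\sigma),\Theta_\rho)\]
is injective. It is an isomorphism for $H=-K$.
\end{cor}

The restriction to del Pezzo surfaces is essentially forced.

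\begin{thm}\label{counter}
Let $S$ be a rational surface which is neither del Pezzo nor the blowup of a del Pezzo surface of degree one at the base point of its anticanonical pencil. Let $\rho=(1,0,0)$. There are a polarization $H$ with $H\cdot K<0$ and a class $\sigma=(2,L,2)$ such that $M_H(\sigma)$ has positive dimension and contains stable sheaves, while $\SD_{\sigma,\rho}$ is nonzero and not injective.
\end{thm}

In particular, the positivity hypothesis in \cite{GL} cannot be removed over $\mathbb F_e$ for $e\geqslant2$. We do not decide the conjecture for the elliptic surfaces excluded in Theorem~\ref{counter}. Nor do we treat classes of rank zero, classes without stable sheaves, or pairs with $\mu(\sigma)+\mu(\rho)\leqslant0$.

Here is the idea of the proof of Theorem~\ref{main}. As in \cite{MO,BGJ,GL}, we consider sequences $0\to E\to V\to F\to0$ with $[E]=\sigma^\vee$ and $[F]=\rho$. Instead of counting them, we use that the canonical bundle of the Quot scheme is the theta bundle. If there were finitely many sequences, all reduced, the residue theorem would give the interpolation formula
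\[\varphi(F')=\sum_i\varphi(F_i)\,\frac{\theta(E_i,F')}{\theta(E_i,F_i)},\qquad \varphi\in H^0(M(\rho),\Theta_\sigma),\]
and so theta functions would span. In general the sum becomes a trace on a derived Quot space, formed in the heart of a Bridgeland stability condition. What must be shown is that obstructed kernels $E$ contribute no new sections. We remove them in three steps with the quantization theorem of Teleman and Halpern-Leistner \cite{Tel,HL}. Its weight conditions follow from the Hodge index theorem.

Section~\ref{s:prelim} collects numerical facts and recalls stability conditions. Section~\ref{s:moduli} compares $M(\rho)$ with moduli of complexes. In \S\ref{s:sd} we prove Theorem~\ref{main} and Corollary~\ref{hilb}, assuming a statement about Quot spaces that is proved in \S\ref{s:quot}. Theorem~\ref{counter} is proved in \S\ref{s:counter}.

\section{Del Pezzo surfaces and stability conditions}\label{s:prelim}

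Until the end of \S\ref{s:quot} we assume the hypotheses of Theorem~\ref{main}, including $\SD_{\sigma,\rho}\neq0$.

\subsection{Numerical classes}
Put $d=K^2$, $Q(u)=-\chi(u,u)$, and
\[\{u,v\}=\chi(u,v)-\chi(v,u)=r(u)\deg v-r(v)\deg u.\]
Let $\alpha=\sigma^\vee$ and $\beta=\rho$, with ranks $r_\alpha,r_\beta$ and slopes $a<b$. Write $Q_\alpha=Q(\alpha)$ and $Q_\beta=Q(\beta)$. Then
\[\chi(\alpha,\beta)=0,\qquad m:=\{\alpha,\beta\}=-\chi(\beta,\alpha)>0.\]
For classes of positive rank with $\delta=\mu(v)-\mu(u)$, Riemann--Roch and the Hodge index theorem give
\begin{equation}\label{rr}
\frac{2\chi(u,v)}{r(u)r(v)}\leqslant-\frac{Q(u)}{r(u)^2}-\frac{Q(v)}{r(v)^2}+\frac{\delta(\delta+d)}d.
\end{equation}
For $u\in\mathrm K(S)$ and $t\in\mathbb R$, define $p_t=p_t(u)$ and $q_t=q_t(u)$ by
\[mp_t=\{u,\beta\}+tdr_\beta\, r(u),\qquad mq_t=\{\alpha,u\}-tdr_\alpha\, r(u).\]
Thus $p_t\alpha+q_t\beta$ has the rank and degree of $ue^{tK}$. In particular $r(u)=p_tr_\alpha+q_tr_\beta$.

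\begin{lem}\label{hodge}
We have
\begin{multline*}
Q(u)\leqslant-2p_t\chi(u,\alpha)-2q_t\chi(u,\beta)\\
-p_t^2Q_\alpha-q_t^2Q_\beta-mp_tq_t-t(1-t)d\,r(u)^2.
\end{multline*}
\end{lem}
\begin{proof}
Let $c=p_t\alpha+q_t\beta$. The class $ue^{tK}-c$ has rank and degree zero, so $Q(ue^{tK}-c)\leqslant0$ by the Hodge index theorem. Expand this using $Q(ue^{tK})=Q(u)$ and
\[\chi(c,ue^{tK})=\chi(ue^{tK},c)=\chi(u,c)+\tfrac12t(1-t)d\,r(u)^2.\qedhere\]
\end{proof}

A simple $\mu$-semistable sheaf has $\Ext^2=0$, so its class has $Q\geqslant-1$. We call $\sigma$ or $\rho$ \emph{rigid} if $Q=-1$.

\begin{lem}\label{simple}
If $\sigma$ is rigid, then $M(\sigma)$ consists of one $\mu$-stable bundle $W$, and similarly for $\rho$. Let $M$ be any $\mu$-stable sheaf.
\begin{enumerate}[(a)]
\item If $a-d\leqslant\mu(M)\leqslant a$, then $\chi(\alpha,M)\leqslant0$, unless $\sigma$ is rigid and $M$ is $W^*$ or $W^*(K)$, in which case $\chi(\alpha,M)=1$.
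\item Suppose $\rho$ is not rigid. Then $\chi(\beta,M)\leqslant0$ if $b-d\leqslant\mu(M)\leqslant b$, and $\chi(M,\beta)\leqslant0$ if $b\leqslant\mu(M)\leqslant b+d$.
\end{enumerate}
\end{lem}
\begin{proof}
Passing to $M^{**}$ increases these Euler characteristics, so assume $M$ is locally free. In the interior of each interval, $\Hom$ and $\Ext^2$ vanish by stability. Duality reduces the endpoints to the following claim: if $F$ is simple and $\mu$-semistable, $\mu(M)=\mu(F)$, and $\chi(M,F)>0$, then $F\cong M$.

Indeed, $\chi(F,M)=\chi(M,F)>0$, so there are nonzero maps $F\to M\to F$. The second is injective, so the composite is an automorphism, which proves the claim.

If $F$ is rigid, the claim applies to the double dual of one of its $\mu$-stable factors, so $F$ is a $\mu$-stable bundle. Any $\mu$-semistable $F'$ of the same class has $\chi(F,F')=1$, hence is isomorphic to $F$.
\end{proof}

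\subsection{Tilted hearts}
Let $\A_s$ be the usual tilt of $\operatorname{Coh}(S)$ at $s\in\mathbb R$. Its objects have $H^{-1}$ torsion-free with Harder--Narasimhan slopes $\leqslant s$, and $H^0$ with slopes $>s$. Write $H^i_s$ for cohomology in this heart. Write $\A_s[\geqslant0]$ and $\A_s[\leqslant0]$ for the extension closures of its non-negative and non-positive shifts. For a linear function $z$ on $\mathrm K(S)$, set
\begin{align*}
\mathsf T^z_s&=\{G\in\A_s[\geqslant0]: z\geqslant0\text{ on all quotients of }H^0_s(G)\},\\
\mathsf F^z_s&=\{G\in\A_s[\leqslant0]: z\leqslant0\text{ on all subobjects of }H^0_s(G)\}.
\end{align*}

\begin{lem}\label{move}
Suppose $s_1<s_2$ and $z\leqslant0$ on $\mu$-semistable sheaves with slope in $(s_1,s_2]$. Then $\mathsf T^z_{s_2}\subset\mathsf T^z_{s_1}$ and $\mathsf F^z_{s_1}\subset\mathsf F^z_{s_2}$.
\end{lem}
\begin{proof}
Let $G\in\mathsf T^z_{s_2}$, and let $J$ be a quotient of $H^0_{s_1}(G)$. The fiber $N$ of $G\to J$ lies in $\A_{s_1}[\geqslant0]$. As $G$ has no nonzero map to $\A_{s_2}[-1]$, we have $J\in\A_{s_2}$. In the exact sequence $H^0_{s_2}(G)\to J\to H^1_{s_2}(N)\to0$, the last term is $M[1]$ for a sheaf $M$ with slopes in $(s_1,s_2]$. Hence $z(J)\geqslant-z(M)\geqslant0$. Reversing the arrows proves the second inclusion.
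\end{proof}

\subsection{Stability conditions}\label{ss:stab}
Call $(s,z)$ \emph{regular} if $z$ is positive on the class of a point and there is $\eta>0$ such that $z(M)\leqslant-\eta\,r(M)$ for all $\mu$-semistable $M$ with $|\mu(M)-s|<\eta$. We use the following known results.
\begin{enumerate}[(S1)]
\item For regular $(s,z)$, the function $Z=-z+i(\deg-sr)$ on $\A_s$ is a stability condition with the support property. These stability conditions vary continuously and lie in one connected component \cite[\S5]{Del}. For the associated slicing, $\PP(\geqslant\frac12)=\mathsf T^z_s$ and $\PP(\leqslant\frac12)=\mathsf F^z_s$.
\item Suppose $s,z$ are rational. Upper and lower bounds on phases are open conditions in families. The semistable objects of a given class and phase form a stack of finite type with a proper good moduli space. The hearts $\A_s$ and $\PP(-\frac12,\frac12]$ are noetherian. Their relative Quot spaces are algebraic spaces locally of finite type that satisfy the valuative criterion of properness. See \cite{AP,PT,AHLH} and \cite[\S11 and Part~IV]{BLM}.
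\end{enumerate}

Fix $\epsilon>0$ with $1/\epsilon$ a large integer depending only on $\sigma$, $\rho$ and $S$. From now on,
\[s=a-\epsilon,\qquad s'=b+\epsilon.\]
If $\sigma$ is not rigid, then $(s,\chi(\alpha,-))$ is regular. Indeed, a $\mu$-stable $M$ with slope close enough to $s$ has rank at least $1/(\epsilon r_\alpha)$, so the right side of \eqref{rr} is at most $-\epsilon+O(\epsilon^2)$. In the same way, $(b-\epsilon,\chi(\beta,-))$ and $(s',\chi(-,\beta))$ are regular if $\rho$ is not rigid.

\section{Moduli spaces and wall-crossing}\label{s:moduli}

We show that sections of $\Theta_\sigma$ extend from $M(\rho)$ to certain stacks of complexes. The approach is modeled on the work of Li and Zhao over $\mathbb P^2$ \cite{LZ}. Set
\[x_\lambda=\chi(\alpha,-)-\lambda\{-,\beta\},\qquad
\lambda_0=\begin{cases}1/m&\text{if $\sigma$ is rigid,}\\0&\text{otherwise.}\end{cases}\]
The pair $(s,x_\lambda)$ is regular for $\lambda>0$ by Lemma~\ref{simple}(a), and for $\lambda=0$ if $\sigma$ is not rigid. Let $\PP_\lambda$ be its slicing, and let $\M^\lambda$ be the stack of objects of class $\beta$ in $\PP_\lambda(\frac12)$.

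Walls in $\lambda$ are locally finite. For $\lambda\gg0$ the stack $\M^\lambda$ is the stack $\M^\infty$ of semistable sheaves of class $\rho$, with the same Jordan--H\"older factors. This is the large volume limit; see \cite[\S6]{MS}.

\subsection{Smoothness and irreducibility}
Put $a_\lambda=a-\lambda dr_\beta/r_\alpha$. Serre duality gives
\begin{equation}\label{shift}
x_\lambda(u)-x_\lambda(u(K))=r_\alpha(\deg u-a_\lambda r(u)).
\end{equation}
Let $\lambda\geqslant\lambda_0$. By Lemma~\ref{simple}(a), $x_\lambda\leqslant0$ on $\mu$-semistable sheaves with slope in $[a-d,a]$. Twisting repeatedly by $K$ and using \eqref{shift}, we get
\begin{equation}\label{neg}
x_\lambda(M)<0\quad\text{if $M$ is $\mu$-semistable and }a_\lambda\leqslant\mu(M)<a.
\end{equation}

\begin{lem}\label{twist}
Let $\lambda\geqslant\lambda_0$, $T\in\PP_\lambda(\geqslant\frac12)$ and $N\in\PP_\lambda(\leqslant\frac12)$. Then $\Hom(T(-K),N)=0$, that is, $\Ext^2(N,T)=0$. In particular $\M^\lambda$ is smooth.
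\end{lem}
\begin{proof}
By Lemma~\ref{move}, $T\in\mathsf T^{x_\lambda}_{a-d}$ and $N\in\mathsf F^{x_\lambda}_a$. A nonzero map $T(-K)\to N$ therefore has an image $J\neq0$ in $\A_a$ with $x_\lambda(J)\leqslant0\leqslant x_\lambda(J(K))$.

If $H^{-1}(N)\neq0$, its maximal destabilizing subsheaf $M$ has slope $\leqslant s$, and $M[1]\subset H^0_s(N)$ forces $x_\lambda(M)\geqslant0$. By \eqref{neg}, $\mu(M)<a_\lambda$. So $H^{-1}(J)\subset H^{-1}(N)$ has slopes $<a_\lambda$, while $H^0(J)$ has slopes $>a\geqslant a_\lambda$. Now \eqref{shift} shows that $J$ is a zero-dimensional sheaf. But then $x_\lambda(J)>0$, a contradiction.
\end{proof}

\begin{lem}\label{conn}
The stack $\M^\infty$ is irreducible.
\end{lem}
\begin{proof}
We use an argument going back to Mukai; compare \cite{ES}. Choose $P=\oo(jK)^{\oplus N}$ with $-jd\leqslant s$ such that every $F\in\M^\infty$ is a quotient of $P$ and $\Ext^{>0}(P,F)=0$. Then take $\lambda\gg0$. Nonzero quotients of $P[1]$ in $\A_s$ are shifts of sheaves with slopes in $[-jd,s]$. So \eqref{neg} shows that $P\in\PP_\lambda(-\frac12,\frac12]$.

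Let $Y$ be the proper space of quotients of $P$ of class $\beta$ in this heart. It surjects onto $\M^\infty$. For a point $\xi\in Y$ with kernel $N_\xi$, and any $F\in\M^\infty$, Lemma~\ref{twist} gives $\Ext^{>0}(N_\xi,F)=0$. Hence $Y$ is smooth, and the spaces $\Hom(N_\xi,F)$ form a vector bundle on $Y$ of rank $\dim Y$. The section $N_\xi\to P\to F$ vanishes only at $\xi$, and does so transversally.

The $K$-theory class of this bundle does not depend on $\xi$. Thus all points of $Y$ have the same cohomology class, and $Y$ is connected.
\end{proof}

The same holds for $\sigma$. We can therefore fix stable sheaves $W_0$ and $F_0$ of classes $\sigma$ and $\rho$ with $\theta(W_0,F_0)\neq0$. Let $E_0=W_0^\vee$ be the derived dual, so that $\RHom(E_0,F_0)=0$. There is a triangle $W_0^*\to E_0\to T[-1]$ with $T$ zero-dimensional.

\begin{lem}\label{orth}
Let $W$ be $\mu$-semistable of class $\sigma$, and let $F\in\A_s$ satisfy $\RHom(W^\vee,F)=0$. Then $x_0\leqslant0$ on subobjects of $F$. Moreover, every proper nonzero subobject $G\subset F_0$ has $x_0(G)\leqslant0\leqslant\{G,\beta\}$, and not both numbers vanish. Hence $F_0$ is stable in $\PP_\lambda$ for all $\lambda>0$.
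\end{lem}
\begin{proof}
Let $G\subset F$. Enlarging $G$, which increases $x_0$, we may assume $F/G$ has no zero-dimensional subobject. Then $\Hom(W^\vee,(F/G)[-1])=0$, so $\Hom(W^\vee,G)=0$. Also $\Ext^2(W^\vee,G)=0$, because $W^\vee(K)\in\A_s[-1]$. Thus $x_0(G)\leqslant0$.

A subobject $G$ of $F_0$ is a torsion-free sheaf of slope $\leqslant b$, and it is a subsheaf if the slope is $b$. So the remaining claims follow from the stability of $F_0$.
\end{proof}

\subsection{Crossing the walls}

\begin{prop}\label{walls}
Suppose $\rho$ is not rigid and $\lambda\geqslant\lambda_0$. Then $\M^\lambda$ is smooth and irreducible. If $\lambda>0$, the complement of $\M^\infty$ in $\M^\lambda$ has codimension $\geqslant2$.
\end{prop}
\begin{proof}
We first note that $Q\leqslant0$ on $\ker Z$. In rank zero this is the Hodge index theorem. If $u\in\ker Z$ is a real class of rank one, then $\chi(\alpha,u)=\lambda\{u,\beta\}\geqslant\lambda m/r_\alpha$, and \eqref{rr} gives $Q(u)\leqslant0$.

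For classes $u,v$ of nonzero objects of $\PP_\lambda(\frac12)$, there is $c>0$ with $u-cv\in\ker Z$. Therefore
\begin{equation}\label{cs}
-\chi(u,v)-\chi(v,u)\geqslant2\sqrt{Q(u)Q(v)}\quad\text{if }Q(u),Q(v)\geqslant0.
\end{equation}

Let $\lambda^+$ be slightly larger than $\lambda$. An object $F\in\M^\lambda\setminus\M^{\lambda^+}$ has a subobject $G$ in $\PP_\lambda(\frac12)$ with $\{G,\beta\}<0$. Choose $G$ minimal among those minimizing $\{G,\beta\}$. Put $u=[G]$ and $v=[F/G]$, so that $\chi(v,u)>\chi(u,v)$. By Lemma~\ref{twist}, the stack of such extensions is smooth of dimension $Q_\beta+\chi(u,v)$, while $\dim\M^\lambda=Q_\beta$. By Lemma~\ref{conn} and descending induction over the walls, it suffices to show that $\chi(u,v)\leqslant-2$ for $\lambda>0$, and that $\chi(u,v)\leqslant-1$ for $\lambda=0$.

Let $\lambda>0$ and suppose $\chi(u,v)\geqslant-1$, so that $e=\chi(v,u)\geqslant0$. Since $F_0$ is stable, Lemma~\ref{twist} gives $\chi(\beta,u)\leqslant0$ and $\chi(v,\beta)\leqslant0$. These say that $Q(u)\geqslant e$ and $Q(v)\geqslant e$. Then \eqref{cs} forces $e=0$, $\chi(u,v)=-1$ and $Q(u)Q(v)=0$. But $Q=(1-r)c_1^2+2rc_2-r^2$ is even only when rank and degree are both even. This contradicts $\{v,u\}=1$.

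Let $\lambda=0$ and suppose $\chi(u,v)\geqslant0$. In $\PP_0(\frac12)$, nonzero quotients of $G$ have $\{-,\beta\}<0$, and subobjects of $F/G$ have $\{-,\beta\}\geqslant0$. By Lemma~\ref{orth}, $\Hom(G,F_0)=0$, and a nonzero map $F_0\to F/G$ would be injective, which is impossible. Thus $\chi(u,\beta)\leqslant0$ and $\chi(\beta,v)\leqslant0$, so $Q(u),Q(v)\geqslant0$. This contradicts \eqref{cs}.
\end{proof}

\section{Strange duality}\label{s:sd}

By symmetry, Theorem~\ref{main} follows once we show that $\SD_{\sigma,\rho}$ is injective.

\subsection{Theta sections of complexes}
Consider the derived stack of pairs $(E,F)$ of perfect complexes of classes $(\alpha,\beta)$. A full exceptional sequence on $S$ filters $\RHom(E,F)$ by external tensor products. Taking determinants gives
\[\det\RHom(E,F)^{-1}\cong\Theta_\rho(E)\otimes\Theta_\sigma(F).\]
Where $\RHom(E,F)$ lies in degrees $0$ and $1$, this bundle has a canonical section $\theta(E,F)$. For $E=W^\vee$ it is the section of the introduction.

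\subsection{Rigid classes}
If $\rho$ is rigid, the source of $\SD_{\sigma,\rho}$ has dimension one and there is nothing to prove.

Suppose $\sigma$ is rigid and $\rho$ is not. A subobject of $E_0$ in $\A_s$ is a sheaf with slopes in $(s,a]$. So Lemma~\ref{simple}(a) shows that $E_0$ is stable of phase $\frac12$ for $\lambda=\lambda_0$. For rational $\lambda$ slightly below $\lambda_0$, it is stable of phase $>\frac12$. Hence $\theta(E_0,-)$ vanishes nowhere on $\M^\lambda$, and $\Theta_\sigma$ is trivial there.

The stack $\M^\lambda$ is a non-empty open substack of $\M^{\lambda_0}$ and has a proper good moduli space, so $h^0(\M^\lambda,\Theta_\sigma)=1$. By Proposition~\ref{walls}, $H^0(M(\rho),\Theta_\sigma)$ embeds in this space, and we are done.

\subsection{The trace formula}\label{ss:trace}
From now on $Q_\alpha,Q_\beta\geqslant0$. Set
\[\PP=\PP_{1/2},\qquad\B=\PP(-\tfrac12,\tfrac12],\qquad\M=\M^{1/2}.\]
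The function $-x_{1/2}$ is non-negative on $\B$ and vanishes exactly on $\PP(\frac12)$. By Lemma~\ref{simple}(a), $x_{1/2}\leqslant0$ on subobjects of $W_0^*$ in $\A_s$. Shifts $T[-1]$ of zero-dimensional sheaves have phase $0$. Hence $E_0\in\B$.

Let $\pi\colon\Q\to\M$ be the derived Quot space whose fiber $\Q_{F''}$ over $F''$ parametrizes the exact sequences
\[0\to E\to V=E_0\oplus F''\to F\to0,\qquad[F]=\beta,\]
in $\B$. Every such $F$ lies in $\M$. Thus $\Q$ is open in the derived total space of $\RHom(V,F)$ over $\M\times\M$, and $\pi$ is proper by (S2). Its tangent complex $\RHom(E,F)$ has rank zero and lies in degrees $0,1$ by Lemma~\ref{twist}.

Grothendieck duality \cite[\S6.4]{Lur} gives a trace $\pi_*\omega_\pi\to\oo_\M$ compatible with base change. We need two further facts.
\begin{enumerate}[(i)]
\item $\omega_\pi\cong\det\RHom(E,F)^{-1}$.
\item If a rank zero complex in degrees $0,1$ on a derived space has a nowhere vanishing section, then its determinant section is zero.
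\end{enumerate}

Both are pulled back from a smooth universal case. The higher stack of perfect complexes in degrees $0,1$ is smooth. So is the stack of such complexes with a nonzero section, which has charts $\{(A,w):w\neq0,\ Aw=0\}$ for matrices $A$. On the latter stack the determinant section vanishes at every point, which proves (ii).

The forgetful map between these two smooth stacks is schematic, so its dualizing complex is the graded determinant of its cotangent complex. By base change, the same holds for $\Q\to\M\times\M$. It also holds for the smooth projection $\M\times\M\to\M$. Composing gives (i).

The following statement is proved in \S\ref{s:quot}.

\begin{prop}\label{key}
Let $F_1,\dots,F_l\in\M\cap\M^\infty$ and $c_j\in\Theta_\sigma(F_j)^*$. If the section $\sum c_j\theta(-,F_j)$ of $\Theta_\rho$ vanishes on $M(\sigma)$, then its pullback to the derived space $\Q_{F_0}$ is zero.
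\end{prop}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\Gamma=H^0(\M,\Theta_\sigma)$, a finite-dimensional space. For $\varphi\in\Gamma$ and $F'\in\M$, fact (i) identifies $\varphi(F)\theta(E,F')$ with a section of $\omega_\pi$ with values in the line $\Theta_\sigma(F')$. Its trace is a regular function on $\M$. It is constant, since $\M$ is smooth and connected with a proper good moduli space. Define $\Phi\colon\Gamma\to\Gamma$ by
\[\Phi(\varphi)(F')=\Tr_{\Q_{F_0}}\big(\varphi(F)\theta(E,F')\big)=\Tr_{\Q_{F'}}\big(\varphi(F)\theta(E,F')\big).\]

Suppose $\theta(E_0,F')\neq0$. The split sequence $E_0\to E_0\oplus F'\to F'$ is then an isolated reduced point of $\Q_{F'}$. It contributes a nonzero multiple of $\varphi(F')$ to the trace. At any other point the composite $E\to E_0\oplus F'\to F'$ is nonzero, since otherwise $E\subset E_0$ and so $E=E_0$. By (ii), $\theta(E,F')$ is zero on the rest of $\Q_{F'}$. Such $F'$ are dense in $\M$, so $\Phi$ is injective, and therefore bijective.

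Every element of $H^0(M(\rho),\Theta_\sigma)^*$ has the form $\sum c_j\operatorname{ev}_{F_j}$ with $F_j\in\M\cap\M^\infty$. Suppose it lies in the kernel of $\SD_{\sigma,\rho}$. By Proposition~\ref{key} it annihilates $\Phi(\Gamma)=\Gamma$. By Proposition~\ref{walls}, every section on $M(\rho)$ extends to an element of $\Gamma$. So the functional is zero.
\end{proof}

\subsection{Hilbert schemes of points}

\begin{proof}[Proof of Corollary~\ref{hilb}]
The sheaf $W$ is simple and unobstructed. Replace it by a very general deformation. We claim that it is $\mu$-stable.

If not, move from $H$ towards $-K$. We reach a polarization $H'$ for which $W$ is slope semistable, together with a sequence $0\to W_1\to W\to W_2\to0$ of torsion-free sheaves of equal $H'$-slope and $\mu(W_1)\geqslant\mu(W_2)$. All $\Ext^2(W_i,W_j)$ vanish, as $K\cdot H'<0$. So the relative Quot scheme is smooth at this point, and $\Ext^1(W,W)\to\Ext^1(W_1,W_2)$ is surjective. By generic smoothness this map is zero. Hence $\chi(W_2,W_1)\geqslant\chi(W_1,W_2)\geqslant0$. Simplicity gives $\Hom(W_2,W_1)=0$, so $\Ext^1(W_2,W_1)=0$. The sequence splits, which is absurd.

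Since $W$ is $\mu$-stable and has a section, either $\mu(W)>0$ or $W=\oo$. In the second case $\ell=1$ and both spaces have dimension one. In the first case Theorem~\ref{main} applies, which settles $H=-K$. For general $H$, injectivity says that the sections $\theta(W',-)$ span $H^0(S^{[\ell]},\Theta_\sigma)$. They already do so for $W'$ in the dense open subset of $M(\sigma)$ consisting of $H$-stable sheaves.
\end{proof}

\section{Quot spaces and unstable strata}\label{s:quot}

We now prove Proposition~\ref{key}, keeping the notation of \S\ref{ss:trace}. The kernels $E$ may be obstructed. We cut the stack containing them down to a smooth one without losing sections of $\Theta_\rho$.

\subsection{Four torsion pairs}
Let $\C=\A_{s'}[-1]$. It contains $E_0$ and every $F\in\M^\infty$. Define
\[n=r_\beta(s'r-\deg),\qquad y=-\chi(-,\beta),\]
\[g_0=y,\qquad g_1=y+\tfrac12n,\qquad g_2=y-\tfrac12n,\qquad g_3(u)=g_2(u(-K)).\]
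With $t_0=\epsilon/d$, we have $n=mp_{t_0}$ and
\[g_3=y+\tfrac12mp_{1-t_0}=y+\tfrac12r_\beta\big((b+d-\epsilon)r-\deg\big).\]
By \S\ref{ss:stab}, each pair $(s',-g_i)$ is regular. In particular, on nonzero objects of $\C$ we have $n\geqslant0$, and $g_i>0$ if $n=0$.

Put $\T_i=\mathsf T^{-g_i}_{s'}[-1]$, and let $\F_i$ be its right orthogonal. This is a t-structure. An object of $\C$ lies in $\T_i$ if $g_i\geqslant0$ on its quotients, and in $\F_i$ if $g_i<0$ on its nonzero subobjects. Clearly $\T_2\subset\T_0\subset\T_1$.

For $G\in\C$ and $F\in\M^\infty$, the complex $\RHom(G,F)$ lies in degrees $0,1$, because $F(-K)\in\C[1]$. So if $\RHom(G,F)=0$, then $y\leqslant0$ on subobjects of $G$ and $y\geqslant0$ on its quotients.

\begin{lem}\label{hearts}
\begin{enumerate}[(a)]
\item $\PP(\geqslant\frac12)\subset\T_0$ and $\B[-1]\subset\F_1$. Also $E_0(K)\in\F_1$.
\item $\T_3(-K)\subset\T_2$. On subobjects of an object of $\C\cap\F_3$ we have $y\leqslant0$.
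\item $E_0\in\T_0\cap\T_3\cap\F_2$, and hence $E_0(-K)\in\T_2$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) A general $F\in\M^\infty$ is stable in $\PP(\frac12)$ by Lemma~\ref{orth}, and there are infinitely many such sheaves. Given $T\in\PP(\geqslant\frac12)\subset\C[\geqslant0]$, we can thus choose $F$ with $\Hom(T,F)=0$. Every quotient $J$ of $H^0_\C(T)$ has $\Hom(J,F)=0$, so $y(J)\geqslant0$. This shows $T\in\T_0$.

Next let $N\in\B$ or $N=E_0(K)[1]$. Then $N\in\A_{b-\epsilon}[\leqslant0]$, and $\Hom(F,N)=0$ for some $F\in\M^\infty$: take $F$ general in the first case and $F=F_0$ in the second. Put $z=-g_1$, so that
\begin{equation}\label{cross}
\chi(\beta,-)-z=\tfrac12r_\beta(\deg-(b-\epsilon)r).
\end{equation}
By Lemma~\ref{simple}(b), $z\leqslant0$ on $\mu$-semistable sheaves with slope in $[b-\epsilon,b+\epsilon]$. Hence $\T_1[1]\subset\mathsf T^z_{b-\epsilon}$ by Lemma~\ref{move}.

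A nonzero map from an object of $\T_1[1]$ to $N$ would have an image $J\neq0$ in $\A_{b-\epsilon}$ with $z(J)\geqslant0$. But $\Hom(F,J)=\Ext^2(F,J)=0$, so $\chi(\beta,J)\leqslant0$. By \eqref{cross}, the central charge of $(b-\epsilon,\chi(\beta,-))$ vanishes on $J$, contradicting regularity. Thus $N[-1]\in\F_1$.

(b) Let $M$ be $\mu$-semistable with slope in $(s',s'+d]$. Then
\[-g_2(M)=\chi(M,\beta)+\tfrac12n(M)\leqslant0.\]
For $\mu(M)\leqslant b+d$ this is Lemma~\ref{simple}(b). Otherwise use
\[\chi(M,\beta)=\chi(M(K),\beta)-\{M(K),\beta\}\leqslant\epsilon r_\beta r(M).\]
Lemma~\ref{move} now gives $\T_3(-K)[1]=\mathsf T^{-g_2}_{s'+d}\subset\T_2[1]$.

If an object of $\C$ has a subobject with $y>0$, it has a nonzero subobject $G$ all of whose nonzero quotients have $y>0$. By Lemma~\ref{simple}(b), the slopes of $H^1(G)$ exceed $b+d$. Hence $g_3(G)\geqslant y(G)>0$, and the object is not in $\F_3$.

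(c) Since $\RHom(E_0,F_0)=0$, we have $E_0\in\T_0\cap\F_2$. A quotient $J$ of $E_0$ has zero-dimensional $H^1$, so $g_3(J)\geqslant y(J)\geqslant0$.
\end{proof}

\subsection{Quantization}
We use the following result of Halpern-Leistner \cite{HL}, which extends Teleman's theorem \cite{Tel}.

\begin{thm}\label{quant}
Let $\mathcal X$ be a quasi-compact, quasi-smooth derived stack with affine diagonal. Let $i\colon\mathcal S\hookrightarrow\mathcal X$ be a $\Theta$-stratum, that is, a union of components of the stack of filtrations which maps to $\mathcal X$ by a closed immersion. Normalize weights so that the normal complex $N$ has negative weights. If $\mathcal L$ is a line bundle and $\mathcal L\otimes\det N$ has negative weight on the center of $\mathcal S$, then $R\Gamma(\mathcal X,\mathcal L)\cong R\Gamma(\mathcal X\setminus\mathcal S,\mathcal L)$.
\end{thm}

The hypothesis in \cite{HL} is that $i^!\mathcal L$ has negative weights. Here both stacks are quasi-smooth, so $i^!\mathcal L=\mathcal L\otimes\omega_{\mathcal S}\otimes\omega_{\mathcal X}^{-1}$, which has the weight of $\mathcal L\otimes\det N$.

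Let $(\HH,i)$ be $(\B,0)$, $(\B,1)$, or $(\C,i)$ for any $i$. By Lemma~\ref{hearts}(a), $(\T_i,\F_i)$ induces a torsion pair on $\HH$. For $E\in\HH$ of class $\alpha$, write $0\to E'\to E\to E''\to0$ for the corresponding sequence, and set
\[f=\chi(E',E'')+\chi(E',\beta).\]
In $\HH$ we have $\Ext^{\geqslant3}=0$, by Lemma~\ref{twist} for $\B$ and because $\C(K)\subset\C[\leqslant0]$ for $\C$. So the derived stack of objects of $\HH$ is quasi-smooth.

\begin{lem}\label{strata}
\begin{enumerate}[(a)]
\item $E'$ is the unique subobject of $E$ maximizing $(g_i,n)$ in the lexicographic order. The maximum $c(E)$ is upper semicontinuous.
\item Let $\U$ be an open derived substack of objects of $\HH$ of class $\alpha$, such that $E'\in\C$ and $E'\oplus E''\in\U$ for all $E\in\U$. Let $\U^\circ$ be the open locus where $E'=0$ or $E''=0$, and suppose $f<0$ on $\U\setminus\U^\circ$. If a section of $\Theta_\rho$ vanishes on all quasi-compact opens of $\U^\circ$, then it vanishes on all quasi-compact opens of $\U$.
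\end{enumerate}
\end{lem}
\begin{proof}
The pair $(g_i,n)$ is positive on nonzero objects of the heart $\T_i\cap\F_i[1]$. Hence it is positive on $\HH\cap\T_i$ and negative on $\HH\cap\F_i$, which gives the first claim. By (S2), the sequence at the generic point of a family spreads out, so $c$ is constructible. By the valuative criterion, $c$ does not decrease under specialization. This proves (a). The minimal possible value of $c$ is attained exactly on $\U^\circ$.

Fix a larger value $c$. In the open stack $\U_{\leqslant c}$, consider the two-step filtrations whose subobject has invariant $c$. By (a), these are the canonical ones. Their stack $\mathcal S$ maps to $\U_{\leqslant c}$ injectively on points. The map is unramified because $\Hom(E',E'')=0$. It is quasi-compact by spreading out, and it satisfies the valuative criterion. So $\mathcal S$ is a $\Theta$-stratum.

The normal complex is $\RHom(E',E'')[1]$. Giving $E'$ weight $1$ and $E''$ weight $0$, we see that $\Theta_\rho\otimes\det N$ has weight $f<0$.

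Let $\mathcal Y\subset\U_{\leqslant c}$ be a quasi-compact open. Choose a quasi-compact open of the center containing $E'\oplus E''$ for all $E\in\mathcal Y\cap\mathcal S$, and let $\mathcal S_0\subset\mathcal S$ be its preimage. Enlarge $\mathcal Y$ to a quasi-compact open $\mathcal X$ with $\mathcal X\cap\mathcal S=\mathcal S_0$. By Theorem~\ref{quant}, a section vanishing on $\mathcal X\setminus\mathcal S_0$ vanishes on $\mathcal Y$. As $E'\in\C\cap\T_i$, both entries of $c$ are non-negative with bounded denominators. We conclude by induction on $c$.
\end{proof}

\subsection{Weight estimates}
We apply Lemma~\ref{strata} three times. Two open conditions recur:
\begin{enumerate}
\item[(A)] $y\leqslant Q_\beta$ on all subobjects of $E$;
\item[(B)] $\Hom(E_0(-K),E)=0$.
\end{enumerate}
By Lemma~\ref{strata}(a), condition (A) only involves the $\T_0$-truncation of $E$. So it means the same in $\B$ and in $\C$. Both conditions pass from $E$ to $E'\oplus E''$ when $i=1,2$. For (A) this is because $\T_0,\T_1,\T_2$ are nested. For (B) it is because $E_0(-K)\in\T_2\subset\T_1$.

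Write $u=[E']$ and $v=[E'']$. We have $f=\chi(\alpha,v)+y(v)+Q(v)$. Lemma~\ref{hodge}, applied to $v$ with $0\leqslant t\leqslant1$, gives
\begin{equation}\label{fv}
f\leqslant(1-2p_t)\chi(\alpha,v)+(1+2q_t)y(v)+mp_t(2q_0-q_t)-p_t^2Q_\alpha-q_t^2Q_\beta,
\end{equation}
where $p_t,q_t$ are those of $v$. We will also use that
\begin{equation}\label{interval}
(1\pm2q)h+q^2Q_\beta\geqslant0\quad\text{for }0\leqslant h\leqslant Q_\beta\text{ and all real }q,
\end{equation}
as one sees at the two endpoints.

\subsubsection*{Step 1: $(\HH,i)=(\B,1)$}
Let $\U_1$ consist of the $E\in\B\cap\C[\leqslant0]$ satisfying (A), (B) and $g_1(E')\leqslant g_1(\alpha+\beta)$. For such $E$ we have $E'\in\C$ and $E'\oplus E''\in\U_1$.

The kernels parametrized by $\Q_{F_0}$ lie in $\U_1$. Indeed, $V=E_0\oplus F_0$ lies in $\C\cap\T_0$, which bounds $y$ and $g_1$ on its subobjects by their values on $V$. We have $F[-1]\in\C[\leqslant0]\cap\F_1$. Finally, $\Hom(E_0(-K),E_0)=0$ by Lemma~\ref{hearts}(c), and $H^0(W_0\otimes F_0(K))=0$ because $H^0(W_0\otimes F_0)=0$. These facts give $E\in\C[\leqslant0]$ and (B).

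Suppose $E''\neq0$. Put $(p,q)=(p_0(v),q_0(v))$, $k=-x_{1/2}(v)$, and
\[Y=y+\tfrac12\{-,\beta\}=g_1-\tfrac12\epsilon r_\beta r.\]
Then \eqref{fv} with $t=0$ becomes
\begin{equation}\label{step1}
f\leqslant-\big[(1-2p)k+p^2(Q_\alpha+m)\big]+\big[(1+2q)Y(v)-q^2Q_\beta\big].
\end{equation}

We have $k>0$, since $\PP(\frac12)\subset\T_1$. Also $k\leqslant Q_\alpha+m/2$, since $E'\in\B$. With $\bar k=k/(Q_\alpha+m)$, the first bracket equals
\[(Q_\alpha+m)(p-\bar k)^2+k(1-\bar k).\]
As $k$ is a half-integer, this is at least $C_1(1+p^2)$ for a constant $C_1>0$ depending only on $\alpha,\beta$.

If $q\geqslant-\frac12$, then $g_1(v)\leqslant0$ bounds the second bracket by
\[-\tfrac12\epsilon r_\beta(1+2q)(pr_\alpha+qr_\beta).\]
If $q\leqslant-\frac12$, write the second bracket as $(1+2q)Y(\beta+v)-(1+q)^2Q_\beta$. Since $g_1(\beta+v)\geqslant0$, it is at most
\[-\tfrac12\epsilon r_\beta(1+2q)(pr_\alpha+(1+q)r_\beta).\]
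Both bounds are concave quadratics in $q$. So both are at most $C_2\epsilon(1+p^2)$, with $C_2$ depending only on $\alpha,\beta$. For our small $\epsilon$, \eqref{step1} gives $f<0$.

\subsubsection*{Step 2: $(\HH,i)=(\C,2)$}
Let $\U_2$ consist of the $E\in\C\cap\T_1$ satisfying (A) and (B). It contains $\U_1^\circ$, where $E''=0$, and it is stable under $E\mapsto E'\oplus E''$.

Suppose $E'\neq0$, and put $h=y(u)$ and $(p,q)=(p_{t_0}(u),q_{t_0}(u))$. We have $0<h\leqslant Q_\beta$. Moreover $\chi(u,\alpha)\leqslant0$, because $\Hom(E',E_0)=0$ by Lemma~\ref{hearts}(c) and $\Ext^2(E',E_0)=0$ by (B). The inequalities $g_2(u)\geqslant0$ and $g_1(v)\geqslant0$ read
\[0\leqslant mp\leqslant2h\leqslant m+\epsilon r_\alpha r_\beta-mp.\]
If $p>\frac12$, the integer $4h$ would lie strictly between $m$ and $m+2\epsilon r_\alpha r_\beta$. So $p\leqslant\frac12$.

Apply Lemma~\ref{hodge} to $f=\chi(u,\alpha)-h+Q(u)$. We get
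\[f\leqslant-(1-2q)h-q^2Q_\beta-mpq-t_0(1-t_0)d\,r(u)^2.\]
If $q\leqslant0$, then $f\leqslant-h+q(2h-mp)<0$. If $q>0$, then $r(u)>0$, and $f<0$ by \eqref{interval}.

\subsubsection*{Step 3: $(\HH,i)=(\C,3)$}
Let $\U_3$ consist of the $E\in\C\cap\F_2$ satisfying (A) and $\Hom(E,E_0(K))=0$. It contains $\U_2^\circ$, where $E'=0$, by Lemma~\ref{hearts}(a). It is stable under $E\mapsto E'\oplus E''$ by Lemma~\ref{hearts}(b). Indeed, $y\leqslant0$ on subobjects of $E''$, and $\Hom(E'(-K),E_0)=0$.

Suppose $E''\neq0$, and put $h=y(u)=-y(v)$, so that $0\leqslant h\leqslant Q_\beta$. We have $\chi(\alpha,v)\leqslant0$, because $E_0\in\T_3$ and $\Hom(E'',E_0(K))=0$. Let $p_t,q_t$ be those of $v$, and note that $p_{t_0}\geqslant0$. The inequalities $g_3(v)<0$ and $g_2(u)\leqslant0$ read
\[mp_{1-t_0}<2h\leqslant m+\epsilon r_\alpha r_\beta-mp_{t_0}.\]
Since $2mp_{1/2}=mp_{t_0}+mp_{1-t_0}$ is an integer, $p_{1/2}\leqslant\frac12$. Let $t\in[0,\frac12]$ be minimal with $p_t\leqslant\frac12$. Then \eqref{fv} gives
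\[f\leqslant-(1+2q_t)h-q_t^2Q_\beta+mp_t(2q_0-q_t).\]

If $r(v)<0$, then $p_t>0$ and $q_0\leqslant q_t<0$, so $f<0$ by \eqref{interval}.

If $r(v)\geqslant0$, then $p_t$ is non-decreasing in $t$. So $t=0$, $h>0$ and $mp_0<2h$. For $q_0\geqslant0$ we get $f\leqslant-h-q_0(2h-mp_0)<0$. For $q_0<0$ we have $p_0>0$, and $f\leqslant mp_0q_0<0$.

\begin{proof}[Proof of Proposition~\ref{key}]
The section $\psi=\sum c_j\theta(-,F_j)$ is defined on each $\U_i$. By the three steps and Lemma~\ref{strata}, it suffices to show that it vanishes on $\U_3^\circ$. An object $E$ of this stack lies in $\F_2\cap\T_3$, so $\Hom(E(-K),E)=0$ by Lemma~\ref{hearts}(b). Thus $\U_3^\circ$ is smooth, and we may check the vanishing at each point $E$.

If all $\theta(E,F_j)$ vanish, there is nothing to prove. Otherwise $\RHom(E,F_j)=0$ for some $j$, and $y\leqslant0$ on subobjects of $E$. Then $E$ has no subobject $\oo_x[-1]$ for $x\in S$, and $H^0(E)$ has slopes $<s'$. It follows that $E^\vee\in\A_{-s'}$.

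Now exchange $\sigma$ and $\rho$, which replaces $s$ by $-s'$. By Lemma~\ref{orth}, $E^\vee$ belongs to the stack $\M^0$ for the class $\sigma$. That stack is smooth and irreducible by Proposition~\ref{walls}, and $\psi$ vanishes on its dense open substack of semistable sheaves. Hence $\psi(E)=0$.
\end{proof}

\section{Other rational surfaces}\label{s:counter}

Let $\rho=(1,0,0)$ and $\sigma=(2,L,2)$, so that $M(\rho)=S$ and $\Theta_\sigma=L$. The section $\theta_W\in H^0(S,L)$ is zero unless $h^0(W)=2$, in which case it is the determinant of $H^0(W)\otimes\oo\to W$. The strange morphism is injective if and only if the $\theta_W$ span $H^0(S,L)$. We give two constructions in which they have an unexpected fixed component. In both, $L$ is effective and $H\cdot K<0$, so $H^2(W)=0$ for all semistable $W$.

\begin{prop}\label{ex1}
The conclusion of Theorem~\ref{counter} holds if $S$ contains a smooth rational curve $C$ with $C^2=-e\leqslant-2$ whose class is primitive.
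\end{prop}
\begin{proof}
Let $H_0$ be ample and $P=eH_0+(H_0\cdot C)C$. Then $P\cdot C=0$. By Nakai's criterion, $B+jP$ is ample for $j\gg0$ whenever $B\cdot C>0$.

Choose $N_0$ with $N_0\cdot C=e-1$, and let $N=N_0+jP$ with $j\gg0$. Then $N-K$ and $2N-K$ are ample, so $N$ and $2N$ have no higher cohomology. The same holds for $N+C$, which has degree $-1$ on $C$. Let $Y$ be a general set of $\chi(N)-1$ points, and put
\[W_1=(\oo(N+C)\otimes I_Y)^{\oplus2},\qquad L=2N+2C.\]
Then $\theta_{W_1}\neq0$ and $W_1|_C\cong\oo_C(-1)^{\oplus2}$.

Let $A$ be the fiber class of a birational ruling of $S$, and choose $H$ with $H\cdot(K+A)<0$. Both $W_1$ and all $H$-semistable sheaves satisfy $\Ext^2(W,W(-A))=0$. The stack of torsion-free sheaves of class $\sigma$ with this property is irreducible \cite{Wal}. For $j\gg0$ the discriminant is large, so $M_H(\sigma)$ has positive dimension and contains stable sheaves \cite[Theorem~5.1.3]{HuL}.

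Thus a general $W\in M_H(\sigma)$ has $\theta_W\neq0$ and $W|_C\cong\oo_C(-1)^{\oplus2}$. Both of its sections vanish on $C$, so $\theta_W\in H^0(L-2C)$. But
\[h^0(L)\geqslant h^0(2N+C)=h^0(2N)+e-1>h^0(L-2C).\qedhere\]
\end{proof}

\begin{prop}\label{ex2}
The conclusion of Theorem~\ref{counter} holds if $S$ has a birational morphism to the blowup $S'$ of a del Pezzo surface $S_1$ of degree one at a point other than the base point of $|-K_{S_1}|$.
\end{prop}
\begin{proof}
Let $D$, $R$ and $P=D+R$ be the pullbacks to $S$ of $-K_{S'}$, of the exceptional curve of $S'\to S_1$, and of $-K_{S_1}$. Then $h^0(D)=1$ and $h^0(P)=2$, and neither has higher cohomology.

Let $y\in S$ be general. Since $H^0(K+R)=0$, Serre's construction gives a locally free extension
\[0\to\oo(D)\to W_1\to\oo(P)\otimes I_y\to0.\]
It has $L=D+P$, $\chi=2$ and $\theta_{W_1}\neq0$.

Let $H=H_0+jP$ with $H_0$ ample and $j\gg0$, so that $H\cdot K<0$. A destabilizing line subbundle of $W_1(-D)$ has degree at least $H\cdot R/2>0$. It must therefore be $\oo(R-B)$ for a curve $B$ through $y$ with $H\cdot B\leqslant H\cdot R/2$. This is impossible, because $H\cdot B>j$ and $H\cdot R=H_0\cdot R$. So $W_1$ is stable, and $M_H(\sigma)$ has dimension $2$ at $W_1$.

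Every semistable $W$ of this class has $\chi(W(-D))=1$ and $H^2(W(-D))=0$. So it has a section vanishing on $D$, and $\theta_W\in H^0(L-D)$. This space has dimension $2$, whereas $h^0(L)\geqslant\chi(L)=3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{counter}]
Write $S$ as an iterated blowup of some $\mathbb F_e$. The hypothesis of Proposition~\ref{ex1} is inherited by blowups, through strict transforms. It holds for $\mathbb F_e$ with $e\geqslant2$, and for any surface with a $(-2)$-curve. So assume $e\leqslant1$. Let $S'$ be the first surface in the sequence that is not del Pezzo. It is the blowup of a del Pezzo surface $S_1$ at a point $x$.

If $K_{S_1}^2\geqslant2$, then $|-K_{S_1}|$ defines a finite morphism. So $-K_{S'}$ is nef and big but not ample, and $S'$ has a $(-2)$-curve.

If $K_{S_1}^2=1$ and $x$ is not the base point, Proposition~\ref{ex2} applies.

If $x$ is the base point, then $S\neq S'$ by hypothesis. The next center either lies on the exceptional curve and creates a $(-2)$-curve, or it is another point of $S_1$ and Proposition~\ref{ex2} applies.
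\end{proof}

\begin{thebibliography}{99}
\bibitem{Abe} T. Abe, \emph{Deformation of rank 2 quasi-bundles and some strange dualities for rational surfaces}, Duke Math. J. 155 (2010).
\bibitem{AP} D. Abramovich and A. Polishchuk, \emph{Sheaves of t-structures and valuative criteria for stable complexes}, J. Reine Angew. Math. 590 (2006).
\bibitem{AHLH} J. Alper, D. Halpern-Leistner, and J. Heinloth, \emph{Existence of moduli spaces for algebraic stacks}, Invent. Math. 234 (2023).
\bibitem{BLM} A. Bayer, M. Lahoz, E. Macr\`i, H. Nuer, A. Perry, and P. Stellari, \emph{Stability conditions in families}, Publ. Math. IH\'ES 133 (2021).
\bibitem{BGJ} A. Bertram, T. Goller, and D. Johnson, \emph{Le Potier's strange duality, quot schemes, and multiple point formulas for del Pezzo surfaces}, arXiv:1610.04185.
\bibitem{Dan} G. Danila, \emph{R\'esultats sur la conjecture de dualit\'e \'etrange sur le plan projectif}, Bull. Soc. Math. France 130 (2002).
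\bibitem{Del} H. Dell, \emph{Stability conditions on free abelian quotients}, \'Epijournal G\'eom. Alg\'ebrique 9 (2025), Art.~16.
\bibitem{ES} G. Ellingsrud and S. A. Str{\o}mme, \emph{Towards the Chow ring of the Hilbert scheme of $\mathbb P^2$}, J. Reine Angew. Math. 441 (1993).
\bibitem{GL} T. Goller and Y. Lin, \emph{Gaeta resolutions and strange duality over rational surfaces}, arXiv:2205.14827.
\bibitem{GY} L. G\"ottsche and Y. Yuan, \emph{Generating functions for K-theoretic Donaldson invariants and Le Potier's strange duality}, arXiv:1512.06648.
\bibitem{HL} D. Halpern-Leistner, \emph{Derived $\Theta$-stratifications and the $D$-equivalence conjecture}, arXiv:2010.01127.
\bibitem{HuL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge, 2010.
\bibitem{Joh} D. Johnson, \emph{Universal series for Hilbert schemes and strange duality}, arXiv:1708.05743.
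\bibitem{LP} J. Le Potier, \emph{Dualit\'e \'etrange, sur les surfaces}, preprint, 2005.
\bibitem{LZ} C. Li and X. Zhao, \emph{Birational models of moduli spaces of coherent sheaves on the projective plane}, Geom. Topol. 23 (2019).
\bibitem{Lur} J. Lurie, \emph{Spectral algebraic geometry}, 2018.
\bibitem{MS} E. Macr\`i and B. Schmidt, \emph{Lectures on Bridgeland stability}, in Moduli of Curves, Springer, 2017.
\bibitem{MO} A. Marian and D. Oprea, \emph{The level-rank duality for non-abelian theta functions}, Invent. Math. 168 (2007).
\bibitem{MW} K. Matsuki and R. Wentworth, \emph{Mumford--Thaddeus principle on the moduli space of vector bundles on an algebraic surface}, Internat. J. Math. 8 (1997).
\bibitem{PT} D. Piyaratne and Y. Toda, \emph{Moduli of Bridgeland semistable objects on 3-folds and Donaldson--Thomas invariants}, J. Reine Angew. Math. 747 (2019).
\bibitem{Tel} C. Teleman, \emph{The quantization conjecture revisited}, Ann. of Math. 152 (2000).
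\bibitem{Wal} C. Walter, \emph{Irreducibility of moduli spaces of semi-stable sheaves on ruled surfaces}, in Algebraic Geometry (Catania/Barcelona), Dekker, 1998.
\bibitem{Yua} Y. Yuan, \emph{Strange duality on $\mathbb P^2$ via quiver representations}, arXiv:1807.09172.
\end{thebibliography}
\end{document}
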